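# Data-dependent similarity search for all norms and all set similarities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems about search structures that adapt to their data.

1. Every norm on $\mathbb R^d$ admits $O(\log d)$-approximate near neighbor search with near-linear space, $\mathrm{poly}(d)\log n$ query time and polynomial preprocessing. The best previous approximation with efficient queries was $2^{\tilde O(\sqrt{\log d})}$.
2. The space $\ell_p$ admits approximation $O(\log p)$ with polynomial space and $O(d\log n)$ query time. This proves a conjecture stated by Krauthgamer and Petruschka.
3. For set similarity search, skewed product distributions are the worst case. We determine the optimal space–time trade-off among data-dependent search trees.

## 1. Results

McCauley, Mikkelsen and Pagh [MMP] showed that set similarity search gets faster when the index adapts to item frequencies. They assumed independent coordinates with known frequencies. The broader question behind their paper is how much data dependence can achieve. We study it with no assumption on the data.

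In *$c$-approximate near neighbor search* ($c$-ANN) we preprocess a set $S$ of $n$ points. Given a query $y$ within distance $1$ of some $x^*\in S$, we must return a point of $S$ within distance $c$ of $y$. Our structures succeed with probability at least $2/3$ for every fixed $S$ and $y$. Real arithmetic has unit cost, and we assume $n$ is large.

### 1.1 Every norm

The norm $\|\cdot\|$ is given by an evaluation oracle, and points have $\mathrm{poly}(d)$ bits. Write $|\cdot|$ for the Euclidean norm. We use coordinates in which
$$|x|\le\|x\|\le\Gamma|x|,\qquad \Gamma=d^{O(1)}.$$
They exist by John's theorem, and the ellipsoid method finds them [GLS].

**Theorem 1.** Fix $0<\varepsilon\le 1/2$. Every norm on $\mathbb R^d$, $d\ge2$, has a $c$-ANN structure with
$$c=O\big(\varepsilon^{-2}\log^2(1/\varepsilon)\cdot\log d\big),$$
space $\mathrm{poly}(d)\,n^{1+\varepsilon}$, query time $\mathrm{poly}(d)\log n$, and preprocessing time $\mathrm{poly}(n,d)$.

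The best previous results known to me are due to Andoni, Naor, Nikolov, Razenshteyn and Waingarten. The table omits factors $\mathrm{poly}(d)$.

| Source | Approximation | Space | Query | Preprocessing |
|---|---|---|---|---|
| [ANNRW1] | $O(\log d)$ | $n^{1+\varepsilon}$ | $n^\varepsilon$ cell probes, not time-efficient | not efficient |
| [ANNRW2] | $2^{\tilde O(\sqrt{\log d})}$ | $n^{1+\varepsilon}$ | $n^\varepsilon$ | exponential in $d$ |
| [ANNRW2] | $2^{\tilde O((\log d)^{2/3})}$ | $\mathrm{poly}(n)$ | $\mathrm{polylog}\,n$ | polynomial |
| Theorem 1 | $O(\log d)$ | $n^{1+\varepsilon}$ | $\log n$ | polynomial |

The main step is an explicit, efficient form of Naor's average John theorem [N], whose original proof uses duality. Kush, Nikolov and Tang [KNT] proposed efficient average-distortion embeddings as a route to all norms.

### 1.2 The spaces $\ell_p$

**Theorem 2.**

(a) For every $p\ge2$, the space $\ell_p^d$ has an $O(\log p)$-ANN structure with query time $O(d\log n)$, space $d\,n^{O(1)}$, and preprocessing time $\mathrm{poly}(n,d,\log p)$. All constants are absolute.

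(b) For every fixed $p\ge 2$ and $\varepsilon>0$, it has a $(1+\varepsilon)$-ANN structure with query time $O_{p,\varepsilon}(d\log n)$ and space $d\,n^{O_{p,\varepsilon}(1)}$.

Part (a) is the conjecture in [KP]. With polynomial space and query time $\mathrm{poly}(d\log n)$, the known dimension-free approximations were $2^{O(p)}$ [BG] and $p^{O(1)+\log\log p}$ [KP]. See [KPS, BBM+] for results with larger space. Approximation $O(\log p)$ was known with query time $n^\varepsilon$ [AN]. At $p=\log d$, part (a) matches Indyk's $O(\log\log d)$ for $\ell_\infty$ [I].

Part (b) extends the classical result for $p\le2$ [IM, KOR] to all finite $p$.

### 1.3 Set similarity

Fix a finite alphabet $\Sigma$. Let $\Delta$ be the set of distributions on $\Sigma^2$, with the $\ell_1$ metric. For $P\in\Delta$, let $P^\otimes=P_X\otimes P_Y$ be the product of its marginals. The *type* $\tau(x,y)\in\Delta$ of $x,y\in\Sigma^d$ is the distribution of $(x_i,y_i)$ for uniform $i$.

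Fix disjoint closed sets $\mathcal N,\mathcal F\subset\Delta$ of near and far types. In *$(\mathcal N,\mathcal F)$-search*, some $x^*\in S$ has $\tau(x^*,y)\in\mathcal N$, and we must return $x\in S$ with $\tau(x,y)\notin\mathcal F$. A superscript $\eta$ denotes the closed $\eta$-neighborhood.

With $D$ denoting relative entropy, let $H(\lambda,\mu)$ be the set of $P$ such that
$$D(Q\|P)\ge\lambda D(Q_X\|P_X)+\mu D(Q_Y\|P_Y)\quad\text{for all }Q.\tag{1}$$
Call $(\lambda,\mu)\in(0,1)^2$ an *obstruction* if there are finitely many $P_z\in H(\lambda,\mu)$ and convex weights $\omega_z$ with
$$\sum_z\omega_zP_z\in\mathcal N,\qquad \sum_z\omega_zP_z^\otimes\in\mathcal F.\tag{2}$$
This describes a skewed instance as in [MMP]. Coordinates are independent, and a fraction $\omega_z$ of them follow the law $P_z$. The two sums are the *planted* type and the *background* type. Put
$$\mathcal R=\{(\rho_q,\rho_u)\in[0,\infty)^2:\ \mu\rho_q+(1-\mu)(1+\rho_u)\ge\lambda\text{ for every obstruction}\}.$$

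**Theorem 3.** Let $\rho_q,\rho_u\ge0$.

(a) If $(\rho_q,\rho_u)\in\mathcal R$, then for every $\varepsilon>0$ there is $\eta>0$ such that $(\mathcal N^\eta,\mathcal F^\eta)$-search can be solved on every data set with expected query time $O(dn^{\rho_q+\varepsilon})$ and expected space and preprocessing time $O(dn^{1+\rho_u+\varepsilon})$.

(b) Otherwise there is $\varepsilon>0$ such that no data-dependent search tree achieves these space and query bounds, for any $\eta>0$.

Search trees are defined in Section 5. They include locality-sensitive hashing and filtering, the data-dependent trees of [AR, ALRW], and the structure in (a). Part (b) is not a cell-probe bound: function inversion can beat such trade-offs at small space [M].

A reduction from worst-case to random data was known for Euclidean and Hamming distance [AR, ALRW]. For sets, Ahle and Knudsen [AK] solved the random instance optimally among data-independent lists and noted that such a reduction was expected.

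A *set similarity* is a function $f(|x\cap y|,|x\setminus y|,|y\setminus x|)$ that is scale-invariant and continuous away from the origin. Jaccard, cosine and Braun-Blanquet similarity are examples. For $\Sigma=\{0,1\}$, put $f(P)=f(P(1,1),P(1,0),P(0,1))$. Define $\mathcal R(s_1,s_2)$ using the conditions $f\ge s_1$ and $f\le s_2$ in (2).

**Corollary 4.**

(a) Let $s_2<s_2'<s_1'<s_1$. Every point of $\mathcal R(s_1',s_2')$ is achievable, up to factors $\mathrm{poly}(d)n^\varepsilon$, for thresholds $(s_1,s_2)$ on arbitrary nonempty subsets of $[d]$. No point outside $\mathcal R(s_1,s_2)$ is achievable by search trees for thresholds $(s_1',s_2')$.

(b) Consider Braun-Blanquet similarity $|x\cap y|/\max(|x|,|y|)$, the measure of [MMP], with thresholds $0<b_2<b_1<1$. For sparse sets, the best known exponent $\rho_q=\rho_u$ was
$$\rho_0=\min\Big\{\frac{\ln b_1}{\ln b_2},\ \frac{1-b_1}{1+b_1-2b_2}\Big\}$$
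[CP, AR]. For every $b_2<1/2$, a strictly smaller exponent is achievable. For $b_2\ge1/2$, the second term is optimal for search trees.

The proofs of the three theorems are independent.

## 2. Proof of Theorem 1

Let $K=\{\phi:\langle\phi,x\rangle\le\|x\|\text{ for all }x\}$ be the dual ball, and let $\Pi$ be Euclidean projection onto $K$. Every $\phi\in K$ has $|\phi|\le\Gamma$.

Our embedding is the gradient of a smoothed norm, as in Moreau–Nesterov smoothing. The center and scale of the smoothing are fitted to the data.

**Lemma 5 (constructive average John theorem).** Let $X,X'$ be independent samples from a distribution on $n$ points. In polynomial time we can find a map $F$ from $\mathbb R^d$ to Euclidean space with
$$|F(x)-F(y)|^2\le\|x-y\|\ \text{ for all }x,y,\qquad \mathbb E|F(X)-F(X')|^2\ge\frac{\mathbb E\|X-X'\|}{O(\log d)}.$$
After translating so that $\mathbb EX=0$, the map is either $\sqrt{\|x\|}$ or
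$$F(x)=\sqrt{t/2}\;\Pi(v+x/t)\qquad\text{for some }v\in\mathbb R^d,\ t>0.$$

*Proof.* The first map satisfies the upper bound because $(\sqrt a-\sqrt b)^2\le|a-b|$. For the second, use the standard inequality $|\Pi a-\Pi b|^2\le\langle\Pi a-\Pi b,a-b\rangle$. With $a=v+x/t$ and $b=v+y/t$, the right side is at most $2\|x-y\|/t$, because $\Pi a,\Pi b\in K$. So the upper bound holds for every $v$ and $t$.

Let $m=\mathbb E\|X\|\ge\frac12\mathbb E\|X-X'\|$, and assume $m>0$. If $\operatorname{Var}\sqrt{\|X\|}>m/100$, use the first map. Otherwise, since $\mathbb E\sqrt{\|X\|}\le\sqrt m$,
$$\mathbb E\big[\|X\|\,\mathbf 1_{\|X\|>4m}\big]\le4\operatorname{Var}\sqrt{\|X\|}\le m/25.\tag{3}$$

For a function $\phi$ from the support of $X$ to $K$, put $\bar\phi=\mathbb E\phi(X)$ and $\operatorname{Var}\phi=\mathbb E|\phi(X)-\bar\phi|^2$. Consider the concave program
$$V(t)=\max_\phi\ \mathbb E\langle\phi(X),X\rangle-\tfrac t2\operatorname{Var}\phi .$$

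*Maximizers have the required form.* Let $\phi_t$ be a maximizer and $v=\bar\phi_t$. Replace $\operatorname{Var}\phi$ in the objective by $\mathbb E|\phi(X)-v|^2$. This never increases the objective, and leaves it unchanged at $\phi_t$. So $\phi_t$ also maximizes the new objective, which separates over points. Hence $\phi_t(x)=\Pi(v+x/t)$ on the support.

*Small $t$.* Taking $\phi(x)$ to be a norming functional of $x$ gives $V(t)\ge m-t\Gamma^2/2$. So $V(t_0)\ge3m/4$ for $t_0=m/(2\Gamma^2)$.

*Large $t$.* Since $\mathbb EX=0$, the objective equals
$$\mathbb E\big[\langle\phi(X)-\bar\phi,X\rangle-\tfrac t2|\phi(X)-\bar\phi|^2\big]\le\mathbb E\min\Big\{\frac{\|X\|^2}{2t},\,2\|X\|\Big\}.$$
By (3), $V(t)\le8m^2/t+2m/25$, which is below $m/4$ for $t\ge64m$.

Let $L=\lceil\log_2(128\Gamma^2)\rceil$. Some $t=2^jt_0$ with $0\le j<L$ therefore has $V(t)-V(2t)\ge m/(2L)$. Using $\phi_t$ in the program for $2t$ shows $V(t)-V(2t)\le\frac t2\operatorname{Var}\phi_t$. For this $t$,
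$$\mathbb E|F(X)-F(X')|^2=t\operatorname{Var}\phi_t\ge m/L.$$

The ellipsoid method solves these programs, and evaluates $\Pi$, to exponentially small error in polynomial time [GLS]. This suffices. By strong concavity of the separated objective, a solution with error $\xi$ and mean $v$ is within $\sqrt{2\xi/t}$ in $L_2$ of $\Pi(v+x/t)$. ∎

Evaluating $F$ takes $\mathrm{poly}(d)$ time. Its exponentially small error changes only constants below, so we ignore it. Next we turn spread on average into spread with constant probability.

**Lemma 6.** Let $w$ be a distribution on $S$. Let $R$ be the least radius such that $w(B(z,R))\ge1/2$ for some $z\in S$, and suppose $R>0$. In polynomial time we can find a concatenation $F$ of $O(\log d)$ maps as above such that every Euclidean ball of radius $\sqrt R/4$ contains $F(X)$, for $X\sim w$, with probability at most $3/4$.

*Proof.* Start with $F(x)=\sqrt{\|x-z\|}$. While some set
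$$G=\{x\in S:|F(x)-F(x_0)|\le\sqrt R/2\},\qquad x_0\in S,$$
has mass above $3/4$, append the map of Lemma 5 for $w$ conditioned on $G$. On termination, the conclusion follows from the triangle inequality.

It remains to count iterations. The image $F(G)$ has diameter at most $\sqrt R$, and $G$ meets $B(z,R)$. The first coordinate of $F$ then gives $G\subset B(z,4R)$.

By minimality of $R$, every open ball of radius $R$ centered in $S$ has mass below $1/2$. So the mean distance within $G$ is at least $R/3$.

Consider the potential $\mathbb E\min\{|F(X)-F(X')|^2,9R\}$. On $G\times G$, squared distances are at most $R$ before the step and grow by at most $8R$, so the truncation is inactive there. Each step therefore adds $\Omega(R/\log d)$ to the potential, and there are $O(\log d)$ steps. ∎

### The data structure

The structure is a single decision tree. Points separated from the query lose weight instead of being discarded, as in searching with lies and weighted majority.

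Let $\kappa>0$ be the absolute constant in (4) below. Put $T=\lceil(24/\kappa)\ln n\rceil$. Choose $\beta=\Theta(\varepsilon)$ with $\beta\le1/2$ and $(1+\beta)^T\le n^{\varepsilon/3}$.

During preprocessing each node carries weights on $S$, with total $W$. All weights are $1$ at the root. We keep only nodes with $W\ge n^{-\varepsilon/3}$ and depth at most $T$. At a node, compute $z$ and $R$ for the normalized weights.

- **Ball node, if $R\le c-1$.** Store $z$. The only child gives weight $0$ to $B(z,R)$. A query with $\|y-z\|\le c$ returns $z$. Otherwise $x^*\notin B(z,R)$, and the query moves to the child.
- **Hash node, if $R>c-1$.** Take $F$ from Lemma 6, a standard Gaussian vector $g$, and $U$ uniform in $[0,1)$. Store
$$h(x)=\big\lfloor\langle g,F(x)\rangle/\sqrt R+U\big\rfloor\bmod2.$$
Child $b\in\{0,1\}$ multiplies by $\beta$ the weight of each $x$ with $h(x)\ne b$. The query moves to child $h(y)$.

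**Resources.** The total weight at any depth is at most $n(1+\beta)^T\le n^{1+\varepsilon/3}$. So there are at most $(T+1)n^{1+2\varepsilon/3}$ nodes. Each stores $\mathrm{poly}(d)$ words, since weights are not needed at query time. A query visits $O(\log n)$ nodes.

**Correctness.** Follow the query in the unpruned tree. At a hash node, let $\sigma=|F(x)-F(y)|/\sqrt R$. Then
$$\Pr[h(x)\ne h(y)]=\mathbb E\operatorname{dist}(\sigma Z,2\mathbb Z)$$
for a standard Gaussian $Z$. This is at most $\sigma$. It is also continuous, positive for $\sigma>0$, and tends to $1/2$ as $\sigma\to\infty$. Hence, for an absolute $\kappa>0$,
$$\Pr[h(x)\ne h(y)]\ge\kappa\quad\text{whenever }\sigma\ge1/4.\tag{4}$$

By Lemma 6, (4) applies to at least a quarter of the weight. So a hash node multiplies $W$ by at most $1-\kappa/8$ in expectation. A ball node at least halves $W$. By Markov's inequality, the query reaches depth $T$ with $W\ge n^{-\varepsilon/3}$ with probability at most $n^{-2+\varepsilon/3}$.

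A hash node separates $x^*$ from $y$ with probability at most $\delta=O(\sqrt{(\log d)/c})$. With probability at least $0.95$, this happens at most $20\delta T$ times in the first $T$ steps. For $c$ as in the theorem, the weight of $x^*$ then stays at least $\beta^{20\delta T}\ge n^{-\varepsilon/3}$.

So with probability $0.95-o(1)$, the query stays in the pruned tree and returns a point before depth $T$. ∎

## 3. Proof of Theorem 2

We again maintain weights on $S$. In each round the query sends $O(1)$ bits on average, and the logarithm of the weight of $x^*$ grows by $\Omega(1)$ on average.

Several ingredients are borrowed. Coordinate medians and sampled coordinates appear in [BBM+], and halving the exponent appears in [KPS]. The reweighting of coordinates is a change of density, as in Banach space theory. The coding by exponential clocks is from [LE].

**Lemma 7.** Let $A=10^4$, $c_0=4A(1+\log_2p)$ and $c=2c_0+3$. Given a distribution $w$ on $S$, we can efficiently construct a point $z\in S$ and a random question of $O(d)$ words with these properties.

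- A query computes a randomized answer $a\in\{1,\dots,2d+4\}$ in time $O(d)$.
- Each answer has a function $e_a:S\to[1/8,\infty)$, independent of the query, with $\mathbb E_we_a\le1$.
- If $x^*\in S$, $\|x^*-y\|_p\le1$ and $\|z-y\|_p>c$, then $\mathbb E\ln e_a(x^*)\ge1/50$ and $\mathbb E\ln a\le4$.

*Proof.* Translate so that $0$ is a $w$-median of every coordinate. Let $z$ be a point of $S$ of least norm.

**A chain of norms.** Let $N_0=\|\cdot\|_p$. Suppose $N_j(x)=(\sum_i\alpha_i|x_i|^s)^{1/s}$, where $s=p/2^j$ and all $\alpha_i>0$. Let $R=R_j$ be a $w$-median of $N_j$. Put $M=R+3$ and $G=\{x:N_j(x)\le R+2\}$.

Since $\mathbb E_w[\mathbf 1_GN_j^s]<M^s$, we can choose a positive probability vector $\nu$ with $\mathbb E_w[\mathbf 1_G\alpha_i|x_i|^s]\le\nu_iM^s$ for all $i$. Put $u_i(x)=(\alpha_i/\nu_i)^{1/s}|x_i|$. Then
$$N_j(x)=\|u(x)\|_{L_s(\nu)},\qquad\mathbb E_w\big[\mathbf 1_G\,(u_i(x)/M)^s\big]\le1\ \text{ for every }i.\tag{5}$$
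Define $N_{j+1}(x)=\|u(x)\|_{L_{s/2}(\nu)}$. Then $N_{j+1}\le N_j\le\|\cdot\|_p$.

If $R_0\le c_0$, stop at $j=0$. Otherwise stop at the first $j$ for which one of the following holds:

- (I) $R_j\ge As$.
- (II) $R_j<As$ and $R_{j+1}\le R_j-4A$.

When $R_0>c_0$, induction shows that every level reached has $j\le\log_2p$ and $R_j>4A$. Indeed, failure of (I) forces $s>4$, and each level passed lowers $R_j$ by less than $4A$. So the process stops, and every $N_j$ used is a norm. Below, $s,R,M,G,\nu,u$ refer to the stopping level.

**Atypical queries.** Answers $1,2,3$ report, respectively,
$$N_j(y)>R+1,\qquad N_j(y)<R-1,\qquad\text{or, in case (II), }\ N_{j+1}(y)>R_{j+1}+1.$$
Each places $x^*$ strictly on one side of a median, in a set $E$ of mass at most $1/2$. Take $e_a=\frac12+\mathbf 1_E$. This gives both required bounds.

If $R_0\le c_0$ and $\|y\|_p\le R_0+1$, then $\|z\|_p\le\|x^*\|_p\le c_0+2$, so $\|z-y\|_p\le c$. We may therefore assume that (I) or (II) holds and that none of the three answers applies. In particular $x^*\in G$.

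**Typical queries.** Write $u_i=u_i(y)$, and put
$$Q(i)=\nu_iu_i^s/N_j(y)^s,\qquad \ell_i=\max\{0,\ s\ln(u_i/M)\}.$$
Let $U=[d]$ in case (I), and $U=\{i:u_i\ge M+2A\}$ in case (II).

The question contains independent $E_1,\dots,E_d\sim\mathrm{Exp}(1)$ and the ranking of the coordinates by increasing $E_i/\nu_i$. The query computes $I=\arg\min_iE_i/Q(i)$, which has law $Q$.

If $I\in U$, then with probability $1/(1+\ell_I)$ the query reports the rank $k$ of $I$ and the sign of $y_I$, as answer $2k+3$ or $2k+4$. For that answer let
$$e_a(x)=\tfrac18+\tfrac32\,\mathbf 1[x_Iy_I>0]+\tfrac18\,\mathbf 1_G(x)\,(u_I(x)/M)^s.$$
The median property and (5) give $\mathbb E_we_a\le1$. In all other cases the query gives answer $4$, with $e_4=1$.

**Two estimates.** First, $Q(U)\ge1/2$. This is trivial in case (I). In case (II), the AM–GM inequality and $R<As$ give
$$Q(U^c)\le\Big(\frac{\sqrt{(M+2A)(R-4A+1)}}{R-1}\Big)^s\le\Big(1-\frac{A-3}{R-1}\Big)^s\le e^{-(A-3)/A}<\tfrac12.$$
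Second, $\sigma:=As/M$ satisfies
$$\sigma\le1+\ell_i\quad\text{for }i\in U.\tag{6}$$
In case (I) we have $\sigma\le1$. In case (II) we have $\ell_i\ge s\ln(1+2A/M)\ge\sigma$.

**Length of the answer.** Let $\Theta=\min_iE_i/Q(i)$. It is $\mathrm{Exp}(1)$ and independent of $I$. Given $I=i$ and $\Theta$, each other $E_l$ equals $Q(l)\Theta$ plus an $\mathrm{Exp}(1)$ variable. So $l$ is ranked before $i$ with probability at most $\nu_l\Theta Q(i)/\nu_i$. Hence $\mathbb E[k\mid I=i]\le1+Q(i)/\nu_i$.

For $i\in U$, (6) gives
$$\ln\frac{Q(i)}{\nu_i}\le\ell_i+\frac{4s}{R-1}\le\ell_i+\sigma\le1+2\ell_i.$$
By Jensen's inequality, $\mathbb E[\ln k\mid I=i]\le2(1+\ell_i)$. The rank is reported with probability $1/(1+\ell_i)$, and then $a\le6k$. So $\mathbb E\ln a\le\ln6+2\le4$.

**Gain.** Let $\theta=A/(4M)\le1/16$. Call $i$ *bad* if $u_i(x^*-y)>\theta u_i$. Since $N_j(x^*-y)\le1$,
$$Q(\text{bad})\le(\theta(R-1))^{-s}\le8/A.$$

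Suppose $i\in U$ is reported and is not bad. Then $x_i^*y_i>0$. If also $\ell_i>0$, then (6) gives
$$s\ln(u_i(x^*)/M)\ge\ell_i-2s\theta=\ell_i-\sigma/2\ge(\ell_i-1)/2.$$
In either case,
$$\ln e_a(x^*)\ge\max\big\{\ln\tfrac{13}8,\ \tfrac{\ell_i-1}2-\ln8\big\}\ge\frac{1+\ell_i}{20}.$$
A bad coordinate loses at most $\ln8$. Therefore
$$\mathbb E\ln e_a(x^*)\ge\frac1{20}\Big(\frac12-\frac8A\Big)-\frac8A\ln8\ge\frac1{50}.\qquad∎$$

**Proof of Theorem 2(a).** The root has uniform weights. Each node stores $z$ and an independent question from Lemma 7. Its child $a$ has weights proportional to $we_a$. The query follows its answers until it meets a point $z$ within distance $c$.

Keep only the nodes whose answer sequence satisfies $\prod_t2a_t^2\le n^{4500}$. (We have not optimized constants.) The depth is $O(\log n)$. Since $\sum_a1/(2a^2)<1$, the sum of $\prod_t1/(2a_t^2)$ over all finite sequences is bounded. So $O(n^{4500})$ nodes are kept.

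In the unpruned tree, $\ln w(x^*)$ starts at $-\ln n$ and never exceeds $0$. Until the query stops, it grows by at least $1/50$ per round in conditional expectation. So the expected number of rounds is at most $50\ln n$. Each round has conditional expectation $\mathbb E\ln(2a^2)\le9$, so $\mathbb E\sum_t\ln(2a_t^2)\le450\ln n$. By Markov's inequality, the query stops inside the kept tree with probability at least $0.9$. ∎

**Proof of Theorem 2(b).** Use (a) to find $z\in S$ within distance $c$ of $y$. We prepare a table for each possible $z$. After translating $z$ to $0$, all relevant points have norm at most $R=c+1$.

Let $g(u)=\operatorname{sgn}(u)\min\{\lfloor|u|\rfloor,2^k\}$. For reals $u,v$ with $M=\max(|u|,|v|)$,
$$\sum_{t\in2^{\mathbb Z}}t^p\,|g(u/t)-g(v/t)|^p=k|u-v|^p\pm O_p(M^p).$$
Indeed, terms with $t>M$ vanish. Each of the $k$ terms with $2^{-k}M<t\le M$ equals $|u-v|^p\pm O_p(tM^{p-1})$. Each remaining term is at most $(2^{k+1}t)^p$.

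Sample a Poisson process on pairs $(i,t)$ with $t\in2^{\mathbb Z}$ and $t\le R$, with intensity $\gamma t^p$. Call $(i,t)$ *active* for $x$ if $t\le|x_i|$. Put $\psi(x)=g(x_i/t)$ if $(i,t)$ is the only active sample, and $\psi(x)=0$ otherwise.

The pairs active for $x$ or $y$ have total intensity at most $4\gamma R^p$. Hence
$$\mathbb E|\psi(x)-\psi(y)|^p=\gamma k\big(\|x-y\|_p^p\pm O_p(R^p/k)\big)\pm O_{p,k}(\gamma^2).$$

Choose $k$ large and then $\gamma$ small, depending only on $p$ and $\varepsilon$. By Hoeffding's inequality, $O_{p,\varepsilon}(\log n)$ independent copies of $\psi$ distinguish distance at most $1$ from distance above $1+\varepsilon$, for all data points at once, with probability $0.99$. The query has $n^{O_{p,\varepsilon}(1)}$ possible sketches. For each, store the point with the smallest estimated distance. ∎

## 4. Proof of Theorem 3(a)

We alternate clustering and filtering, as in [AR]. Here clustering refines a partition of the *coordinates*, and an energy increment bounds its depth. The filters test empirical distributions, as in [D, AK].

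Put $a=\rho_q+\varepsilon/2$ and $b=\rho_u+\varepsilon/2$. A *filter* is a pair of tests, one for data points and one for queries. For $E\subset[d]$, write $\tau_E(x,y)$ and $\tau_E(x)$ for empirical distributions on $E$.

### 4.1 Filters

**Lemma 8.** Let $\mathcal P\subset\Delta$, and suppose the convex hull of $\{(P,P^\otimes):P\in\mathcal P\}$ meets $\mathcal N\times\mathcal F$. Then there is a *plan*, consisting of $P_1,\dots,P_h\in\mathcal P$ and $r>0$, with the following property. For large $B$ and nonempty $E_1,\dots,E_h\subset[d]$, we can draw $B^{O(1)}$ filters, each reading $O(\log B)$ coordinates, such that:

1. If each $\tau_{E_l}(x)$ is within $r$ of $(P_l)_X$, then $x$ passes at most $B^b$ filters in expectation. The analogous bound for queries is $B^a$.
2. If each $\tau_{E_l}(x,y)$ is within $3r$ of $P_l^\otimes$, then $x$ and $y$ share at most $B^{a-1}$ filters in expectation.
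3. If each $\tau_{E_l}(x,y)$ is within $r$ of $P_l$, then they share a filter with probability $1-o(1)$.

*Proof.* For $P\in\mathcal P$ and $Q\ll P$, let $D,D_X,D_Y$ be the three divergences in (1). Consider the convex cone generated by the vectors
$$(D-D_Y-aD_X,\ \ D-(1+b)D_X).$$

Suppose it misses the open negative quadrant. A separating line gives $\mu\in[0,1]$ with $\mathcal P\subset H(\lambda,\mu)$, where $\lambda=\mu a+(1-\mu)(1+b)$. Note that $\lambda+\mu>1$.

Some $P\in\mathcal P$ is not a product, since $\mathcal N\cap\mathcal F=\emptyset$. For it, a suitable $Q=Q_XP_{Y|X}$ has $D=D_X$ and $D_X,D_Y>0$. Then $(1-\lambda)D_X\ge\mu D_Y$, which forces $\mu>0$ and $\lambda<1$. Symmetrically, $\mu<1$. So $(\lambda,\mu)$ is an obstruction violated by $(\rho_q,\rho_u)$, a contradiction.

Hence there are pairs $(P_l,Q_l)$ and weights $c_l>0$ whose weighted sums $\bar D,\bar D_X,\bar D_Y$ make both coordinates negative. Since $\bar D\ge\bar D_Y$, we have $\bar D_X>0$. Scale so that $\bar D_X=1$, and choose $\xi>0$ with
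$$\bar D-\bar D_Y+3\xi\le a,\qquad\bar D-1+3\xi\le b.$$

Let $k_l=\lceil c_l\ln B\rceil$. Round $Q_l$ to a distribution $\hat Q_l$ with denominator $k_l$, without enlarging its support. A filter samples $k_l$ coordinates independently from each $E_l$. A data point passes if its sampled symbols have empirical distribution $(\hat Q_l)_X$ for every $l$. A query passes if they have $(\hat Q_l)_Y$.

By the method of types, $k$ samples from $P$ have a given feasible empirical distribution $\hat Q$ with probability $e^{-kD(\hat Q\|P)-O(\log k)}$. Suppose first that the hypotheses hold with $r=0$. Then:

- A data point passes with probability $B^{-1+o(1)}$.
- A query passes with probability $B^{-\bar D_Y+o(1)}$.
- In case 2, these two events are independent.
- In case 3, the joint empirical distributions equal the $\hat Q_l$ with probability $B^{-\bar D+o(1)}$.

Each event uses only symbols, or pairs of symbols, of positive reference probability. So perturbing the laws by $3r$ changes its probability by a factor $B^{\pm O(r)}$. Choose $r$ so that all errors are at most $B^\xi$, and draw $\lfloor B^{\bar D+2\xi}\rfloor$ independent filters. ∎

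**Lemma 9.** There are finitely many plans and $\eta>0$ with the following property. Suppose a finite mixture has planted type in $\mathcal N^{5\eta}$ and background type in $\mathcal F^{5\eta}$. Then for one of the plans and every $l$, the components within $r$ of $P_l$ have total weight at least $\eta/r$.

*Proof.* The probability measures $\pi$ on $\Delta$ form a weakly compact set, and $\pi\mapsto\int(P,P^\otimes)\,d\pi$ is continuous. For each $\pi$ mapped into $\mathcal N\times\mathcal F$, apply Lemma 8 to its support. On a neighborhood of $\pi$, the open $r$-balls around the $P_l$ have mass bounded below.

Finitely many such neighborhoods cover all these $\pi$. The complement of their union has compact image, at positive distance from $\mathcal N\times\mathcal F$. Any small enough $\eta$ works. ∎

We also take $4\eta<\operatorname{dist}(\mathcal N,\mathcal F)$.

### 4.2 Clustering

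For a partition $\mathcal Z$ of $[d]$ into classes, define
$$\operatorname{dep}(x,y)=\sum_{z\in\mathcal Z}\frac{|z|}d\,\big\|\tau_z(x,y)-\tau_z(x)\otimes\tau_z(y)\big\|_1.$$
The *residual* of $x$ is the vector $\bar x(i,\sigma)=\mathbf 1[x_i=\sigma]-\tau_{z(i)}(x)(\sigma)$, where $z(i)$ is the class of $i$. We use the inner product $\frac1d\sum_{i,\sigma}$, so residuals have norm at most $1$.

Put $\beta=\eta^2/(2|\Sigma|)$. Call $x,x'$ *neighbors* if $\langle\bar x,\bar x'\rangle\ge\beta$. In a set $V$ of $m$ points, call $x$ *popular* if it has at least $\beta m/B$ neighbors.

**Lemma 10.** For every $y$, at most $2^{|\mathcal Z||\Sigma|^2}m/B$ unpopular points have $\operatorname{dep}(x,y)>\eta$.

*Proof.* We have $\operatorname{dep}(x,y)=\max_v\langle\bar x,v\rangle$, where $v(i,\sigma)=s(z(i),\sigma,y_i)$ and $s$ ranges over the $2^{|\mathcal Z||\Sigma|^2}$ sign patterns. Each $v$ has squared norm $|\Sigma|$.

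Fix $v$, and let $V'$ be the set of unpopular points with $\langle\bar x,v\rangle>\eta$. If $V'$ is nonempty, its mean residual has squared norm above $2\beta$. So some $x\in V'$ has average inner product above $2\beta$ with $V'$. Inner products are at most $1$, so $x$ has at least $\beta|V'|$ neighbors. Hence $|V'|<m/B$. ∎

Suppose $x'$ is a neighbor of $x$ and we refine $\mathcal Z$ by the symbols of $x'$. The new residual of $x$ is $\bar x$ minus its projection onto the vectors constant on the new classes. These vectors include $\bar x'$, so the squared norm drops by at least $\beta^2$.

A point therefore undergoes at most $L=\lfloor\beta^{-2}\rfloor$ refinements. All partitions have at most $|\Sigma|^L$ classes, and the bound in Lemma 10 is at most $Cm/B$ for a constant $C$.

### 4.3 The tree

Let $B=n^{1/k}$ for a large constant $k$, and let $J=\lceil2B\ln n/\beta\rceil$. A node has a nonempty set $V$ of $m$ points, a partition, and a stage. The root has $S$, the trivial partition, and stage $0$. A node at stage $k$ is a leaf and stores all its points as *candidates*. Other nodes have three kinds of children.

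1. **Clusters.** Sample $J$ centers from $V$. Assign each point to the first center that is its neighbor, if any. Each center gives a child at the same stage, with the partition refined by that center. Let $V_0$ be the unassigned points. A popular point lies in $V_0$ with probability at most $n^{-2}$.
2. **Small groups.** Split $V_0$ into $O(1)$ groups, within which each $\tau_z(x)$ varies by at most $\eta$. From each group larger than $2Cm/B$, store $\lceil\log_2n\rceil$ random members as candidates. The remaining groups together form one child at the next stage.
3. **Filters.** For every plan and every tuple of unions of classes $E_l$ with $|E_l|\ge\eta d/r$, draw the filters of Lemma 8. Call $x$ *eligible* if $\tau_z(x)$ is within $r$ of $(P_l)_X$ for every $l$ and every class $z\subset E_l$. Define eligibility of queries with $(P_l)_Y$. Each filter gives a child at the next stage, holding the eligible points of $V_0$ that pass it.

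Children of kinds 2 and 3 keep the partition. The query visits all children of kinds 1 and 2, and those of kind 3 whose filter it is eligible for and passes.

For each candidate, the query estimates the distance of the type from $\mathcal F$ to within $\eta$, using a fixed finite net. It returns the candidate if the estimate exceeds $2\eta$. Any output is valid, and any candidate at distance above $3\eta$ is accepted.

**Correctness.** Consider a visited node containing $x^*$. At a leaf, $x^*$ is accepted. If $x^*$ enters a child of kind 1 or 2, the query follows it. Otherwise consider the mixture of the laws $\tau_z(x^*,y)$ with weights $|z|/d$. Its planted type is $\tau(x^*,y)\in\mathcal N^\eta$.

If its background type lies in $\mathcal F^{5\eta}$, take the plan from Lemma 9. Let $E_l$ be the union of the classes whose law is within $r$ of $P_l$. Both points are eligible, and they share a filter with probability $1-o(1)$.

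Otherwise, with probability at least $1-1/n$, the set $V_0$ has no popular point. Then more than half of the group of $x^*$ has $\operatorname{dep}(x,y)\le\eta$. For such $x$, the type $\tau(x,y)$ is within $2\eta$ of the background type, and so more than $3\eta$ from $\mathcal F$. One such point is a candidate with probability at least $1-1/n$.

The depth is at most $k+L$, so the query succeeds with probability $1-o(1)$.

**Cost.** A node has at most $J$ cluster children, of total size at most $m$. For its children at the next stage, in expectation:

- their total size is $O(B^bm)$;
- the number visited is $O(B^a)$;
- the total size of those visited is $O(B^{a-1}m)$.

For the last bound, an eligible pair with $\operatorname{dep}(x,y)\le\eta$ satisfies the hypothesis of Lemma 8(2). There are $O(m/B)$ points of $V_0$ with larger dependence in expectation, and each is counted $O(B^a)$ times. The small groups contain $O(m/B)$ points.

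Every path has at most $k$ stage increases and $L$ cluster steps, in one of $O(1)$ orders. So the expected total size of all nodes is $O(n^{1+b})$. In expectation the query visits $O(J^Ln^a)$ nodes, and the visited leaves have total size $O(n^a)$.

Processing one point or query at a node costs $dB^{O(1)}$. Neither this exponent nor $L$ depends on $k$. Choose $k$ so that $J^LB^{O(1)}\le n^{\varepsilon/2}$. ∎

## 5. Proof of Theorem 3(b)

**The model.** A *search tree* has a public random seed. Arbitrary preprocessing builds a rooted tree with numbered children. Each node has a label and stores at most one data point. The *transcript* of a node lists the child numbers and labels on its path from the root, including its own label. Transcripts must be encoded in $W=n^{o(1)}$ bits.

At a visited node, the query probes a set of child numbers. This set is an arbitrary function of the seed, the query and the transcript. The query continues in every probed child that exists, and may output only a point stored in a visited node. Space is the number of nodes. Time is one plus the number of probes.

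The structure of Section 4 fits this model. First sample $\lceil\log^2n\rceil$ coordinates, which changes types by $o(1)$. Put the partitions in the labels, derive the filters from the seed, and make each candidate a child.

We use the standard functional form of (1) [Nair]. For $\lambda,\mu>0$, we have $P\in H(\lambda,\mu)$ if and only if
$$\mathbb E[f(X)^\lambda g(Y)^\mu]\le(\mathbb Ef)^\lambda(\mathbb Eg)^\mu\quad\text{for all }f,g\ge0.\tag{7}$$
Integrating one coordinate at a time shows that (7) is preserved under products. The argument below extends the hypercontractive bounds of [ALRW, AK] from data-independent lists to data-dependent trees.

**The instance.** Take an obstruction violated by $(\rho_q,\rho_u)$. Then $\rho:=\lambda+\mu-1>0$. Use $d=\lceil\log^2n\rceil$ independent coordinates, of which $\omega_zd\pm1$ have law $P_z$. Call the product law $P$ and its $Y$-marginal $\nu$.

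Draw $x_1,\dots,x_n$ independently from $P_X$. Choose $I\in[n]$ uniformly and draw $y\sim P(\cdot\mid x_I)$. By Hoeffding's inequality, with probability $1-o(1)$ the point $x_I$ is near and all others are far. So a correct tree visits a node storing $x_I$ with probability at least $1/2$.

Let $M$ bound the expected space. Let $T$ bound the expected time for a query drawn from $\nu$ independently of the data. It suffices to prove
$$M^{1-\mu}T^\mu\ge n^\lambda/O(W+\log n).\tag{8}$$

**One set of queries.** Put $w=W+4$, $\theta=n/(8(w+1)M)$ and $\kappa=n/(8(w+1)T)$. For a set $E$ of queries, define
$$\phi_E(x)=\big(P(E\mid x)-\theta-\kappa\nu(E)\big)_+.$$
Let $G=\{\phi_E>0\}$ and $g=P(G\times E)$. Then $\mathbb E\phi_E\le g$, and $P_X(G)$ is at most both $g/\theta$ and $g/(\kappa\nu(E))$. Since $\lambda=(1-\mu)+\rho$, (7) gives
$$g\le(g/\theta)^{1-\mu}\big(g/(\kappa\nu(E))\big)^\rho\,\nu(E)^\mu.$$
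Hence $\mathbb E\phi_E\le\Lambda\nu(E)$, where $\Lambda=(\theta^{1-\mu}\kappa^\rho)^{-1/(1-\lambda)}$.

**All transcripts at once.** Fix the seed. For a possible transcript $t$, let $E_{t,i}$ be the set of queries that would reach $t$ and probe child $i$. These sets do not depend on the data. Put $m_t=\sum_i\nu(E_{t,i})$ and $\Phi_t=\sum_i\phi_{E_{t,i}}$. Then $\mathbb E\Phi_t\le\Lambda m_t$.

By Markov's inequality and independence, the $j$th largest value of $\Phi_t$ on the data exceeds $2en\Lambda m_t/j$ with probability at most $\binom nj(j/2en)^j\le2^{-j}$. Take a union bound over $j>w$ and all $2^W$ transcripts. With probability at least $15/16$, for every $t$,
$$\text{the sum of }\Phi_t\text{ over all but its top }w\text{ data points is at most }2en\Lambda m_t\ln n.\tag{9}$$

**Charging.** Say a node with transcript $t$ *owns* its stored point and the top $w$ points for $\Phi_t$. A successful query visits an owner of $x_I$. Take the highest owner on that path. It is either the root or the child of a node that does not own $x_I$.

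Child $i$ of a node with transcript $t$ is visited with probability
$$P(E_{t,i}\mid x_I)\le\theta+\kappa\nu(E_{t,i})+\phi_{E_{t,i}}(x_I).$$
Sum this over all nodes and the at most $w+1$ points that each owns and its parent does not. Bound the last terms using (9). The sum of $m_t$ over the nodes of the tree has expectation at most $T$. We obtain
$$\frac12\le\frac1{16}+\frac{w+1}n\,(1+\theta M+\kappa T)+2e\Lambda T\ln n.$$
The middle term is $1/4+o(1)$, so $\Lambda T=\Omega(1/\ln n)$. Finally,
$$(\Lambda T)^{1-\lambda}=M^{1-\mu}T^\mu\,(8(w+1)/n)^\lambda,$$
which gives (8). ∎

## 6. Proof of Corollary 4

**(a)** Group the data by size, rounded up to a power of two. Build a structure for each group and each rounded query size. Let $t$ be the larger of the two rounded sizes, so that $t/2<|x\cup y|\le2t$.

Draw $\lceil\log^2n\rceil$ random subsets of $[d]$, each containing every item independently with probability $\gamma/t$. Encode a set by which of these subsets it meets. The probabilities of $(1,1),(1,0),(0,1)$ are
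$$\frac\gamma t\,\big(|x\cap y|,\ |x\setminus y|,\ |y\setminus x|\big)\pm O(\gamma^2).$$
For a small constant $\gamma$, this preserves all similarities to the query to any fixed accuracy, with high probability. Apply Theorem 3(a) to the sets $\{f\ge s_1'\}$ and $\{f\le s_2'\}$, each intersected with $\{P(0,0)\le1-\gamma/4\}$.

The lower bound follows from the instance of Section 5 and the continuity of $f$.

**(b)** The best balanced exponent in $\mathcal R$ is the supremum of $\rho=\lambda+\mu-1$ over obstructions. Let $\rho>0$ and $\alpha=(1-\rho)/(1+\rho)$. For $P\in H(\lambda,\mu)$, write $u=P_X(1)$, $v=P_Y(1)$ and $r=P(1,1)$. Then
$$r\le u^\lambda v^\mu=(uv)^\rho u^{1-\mu}v^{1-\lambda},\tag{10}$$
$$r-uv\le\alpha\sqrt{u(1-v)\,v(1-u)}\le\tfrac\alpha2\,(u+v-2uv).\tag{11}$$
Inequality (10) is (7) for indicators. For (11), expand (7) to second order around constant functions. This bounds the squared correlation by $(1-\lambda)(1-\mu)/(\lambda\mu)=1-\rho/(\lambda\mu)\le\alpha^2$.

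*The case $b_2<1/2$.* Suppose the claim fails. By (a), there are obstructions with thresholds tending to $(b_1,b_2)$ and with $\lambda+\mu-1$ tending to some $\rho\ge\rho_0$.

Rescale the weights so that $\max(\sum\omega_zu_z,\sum\omega_zv_z)=1$. By Carathéodory's theorem, four classes suffice. Pass to a convergent subsequence. A class with $u_z+v_z\to0$ contributes $o(1)$ to $\sum\omega_zr_z$ by (10), so we discard it. The other weights stay bounded, and (7) passes to the limit. We obtain classes in $H(\lambda,\mu)$ with
$$\sum\omega_zu_z\le1,\quad\sum\omega_zv_z\le1,\quad\sum\omega_zu_zv_z\le b_2,\quad\sum\omega_zr_z\ge b_1.$$
Some class is not a product, so $\lambda,\mu<1$ as in Lemma 8.

Summing (10) with Hölder's inequality gives $b_1\le b_2^\rho$. Summing (11) gives $b_1\le\alpha+(1-\alpha)b_2$. Together they say $\rho\le\rho_0$, so one of the two chains is tight. In either case some class has $u=v\in(0,b_2]$, and it attains
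$$r=u^{1+\rho}\qquad\text{or}\qquad r=u^2+\alpha u(1-u).$$

For this class, apply (1) to the law $Q$ obtained by swapping $P(0,0)$ and $P(1,1)$. With $t=u/(1-u)<1$, this gives
$$\frac r{1-2u+r}\le t^{1+\rho}.$$

- The first value of $r$ requires $(1-u)^{1+\rho}-u^{1+\rho}-(1-2u)\le0$. This is false, because the left side is strictly concave on $(0,1/2)$ and vanishes at both ends.
- The second requires $(t+\alpha)/(1+\alpha t)\le t^\rho$. With $t=e^{-2x}$, this says $\tanh(\rho x)\le\rho\tanh x$, which is false for $x>0$ and $0<\rho<1$.

Both cases are contradictory, so an exponent below $\rho_0$ is achievable.

*The case $b_2\ge1/2$.* Mix constant ones with uniform bits of correlation $\alpha=(b_1-b_2)/(1-b_2)$. Let the constant coordinates supply a fraction $2b_2-1$ of each set. The planted and background similarities are then $b_1$ and $b_2$. By Bonami's two-point inequality, both classes lie in $H(\lambda,\lambda)$ with $\lambda=1/(1+\alpha)$. This gives
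$$\rho=\frac{1-b_1}{1+b_1-2b_2}.$$
The formula is continuous in the thresholds, so (a) shows that it is optimal. ∎
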